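\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\qn}{\mathbb Q_n}
\newcommand{\zn}{\mathbb Z^n}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Res}{\operatorname*{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}

\title{The expansion of the percolation threshold\\ on the $n$-cube and on $\zn$:\\ divergence and the scaling window}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The critical probabilities of bond percolation on the $n$-cube and on $\zn$ have asymptotic expansions $\sum a_in^{-i}$, and both series were conjectured to diverge. We prove this by finding the asymptotics of the coefficients. On the cube $a_i\sim i!\log i/(8(\log2)^{i+1})$. On $\zn$ the coefficients grow factorially and change sign about once in every $9.08$ terms. We also prove that the divergent series locates the exponentially narrow scaling window of the cube. Its truncation after $\kappa n$ terms lies below the window for $\kappa<\kappa_-$, inside it for $\kappa_-<\kappa<\kappa_+$, and above it for $\kappa>\kappa_+$, where $\kappa_-\approx0.070$ and $\kappa_+\approx1.636$ are explicit.
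\end{abstract}

\section{Introduction and results}

\subsection{History}

Let each edge of $\qn=\{0,1\}^n$ or of $\zn$ be open with probability $p$, and let $\chi(p)$ be the expected size of the cluster of the origin. On $\zn$, the critical point $p_c$ is where $\chi$ diverges. The cube has $V=2^n$ vertices, and Ajtai, Koml\'os and Szemer\'edi \cite{AKS} showed that a giant component appears at $p\sim1/n$. Bollob\'as, Kohayakawa and {\L}uczak \cite{BKL} sharpened this and asked whether the threshold is $1/(n-1)$.

Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{B2,B3} defined $p_c$ on the cube by
\[
\chi(p_c)=\lambda V^{1/3},
\]
with $\lambda>0$ a small constant. In their terminology, $p$ is \emph{below}, \emph{inside} or \emph{above} the scaling window according as $n(p-p_c)V^{1/3}$ tends to $-\infty$, stays bounded, or tends to $+\infty$. Their work, completed by van der Hofstad and Nachmias \cite{HN}, shows that the transition occurs in this window. The scaling limit inside it was found in \cite{BBN}.

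These results do not say where the window is. The best explicit information is due to van der Hofstad and Slade \cite{HS}: on both graphs there are rational numbers $a_i$ such that, for every fixed $M$,
\begin{equation}\label{expansion}
p_c=p^{(M)}+O(n^{-M-1}),\qquad p^{(M)}=\sum_{i=1}^Ma_in^{-i}.
\end{equation}
On the cube the first coefficients are $1,1,\frac72$ \cite{HS3}. For the coefficients on $\zn$, usually normalized with powers of $2n$, see \cite{GR,HaS,MM}.

Divergence of the series was conjectured in \cite[Section 1.2]{B3} for the cube and in \cite[Section 1]{HS} for both graphs. Neither paper could rule out that the series terminates. The precedent was the exactly solvable spherical model, whose expansion was shown to diverge by Gerber and Fisher \cite{GF}. For self-avoiding walk, Graham \cite{Gr} proved factorial upper bounds on the coefficients and remainders.

\subsection{Main results}

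\begin{theorem}[Coefficients on the cube]\label{thm-cube}
On $\qn$, as $i\to\infty$,
\[
a_i=\frac{i!\,\log i}{8(\log2)^{i+1}}\,[1+o(1)].
\]
\end{theorem}

Thus the series diverges, and no fixed truncation lies in the window. The term of order $\kappa n$ is $e^{-n\psi(\kappa)+o(n)}$, where $\psi(\kappa)=\kappa\log(e\log2/\kappa)$. Let $\kappa_-\approx0.070$ and $\kappa_+\approx1.636$ be the two solutions of $\psi(\kappa)=\frac13\log2$.

\begin{theorem}[Location of the window]\label{thm-window}
Consider $\qn$, with $\lambda$ sufficiently small, and let $M/n\to\kappa\in(0,\infty)$. If $\kappa_-<\kappa<\kappa_+$, then $p^{(M)}$ is inside the scaling window. More precisely,
\begin{equation}\label{centre}
n\,(p^{(M)}-p_c)\,V^{1/3}=\lambda^{-1}+O(\lambda^2)+o(1),
\end{equation}
with an absolute constant in $O(\lambda^2)$. If $\kappa<\kappa_-$ then $p^{(M)}$ is below the window, and if $\kappa>\kappa_+$ it is above. If $\kappa>e\log2$ then $p^{(M)}\to\infty$.
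\end{theorem}

For $\zn$, let $I_0,I_1$ be the modified Bessel functions. The function $I_0-I_1$ has a zero $w_*\approx1.2796+2.9804\ii$. Put $u_*=w_*-\log I_0(w_*)\approx1.5241+0.5494\ii$.

\begin{theorem}[Coefficients on $\zn$]\label{thm-lattice}
On $\zn$, as $i\to\infty$,
\[
a_i=\frac{|w_*|^{3/2}\;i!}{\sqrt{8\pi i}\;|u_*|^{i+1/2}}
\Big[\sin\big((i+\tfrac12)\arg u_*-\tfrac32\arg w_*\big)+O(i^{-1/2})\Big].
\]
In particular the series diverges, and its sign changes have mean spacing $\pi/\arg u_*\approx9.08$.
\end{theorem}

Gerber and Fisher expressed the Borel transform for the spherical model through the inverse function of $w-\log I_0(w)$; see also \cite[Section 2]{Gr}. We borrow this idea. In our setting it describes a single random-walk loop, and the work lies in showing that the other diagrams do not cancel that loop. Section~\ref{sec-exp} sets up an expansion in diagrams, using the standard devices of M\"obius inversion and Feynman parameters. Section~\ref{sec-coef} proves Theorems~\ref{thm-cube} and~\ref{thm-lattice}, and Section~\ref{sec-window} proves Theorem~\ref{thm-window}. Both use contours constructed in Section~\ref{sec-contour}. For $\zn$ that construction relies on two short tables of values of Bessel functions. The results for the cube do not use them.

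\subsection{More conjectures}

The point $u_*$ is not real, and we expect the series for $\zn$ to be Borel summable to $p_c$ for large $n$, as Graham \cite{Gr} conjectured for self-avoiding walk. On the cube, \eqref{centre} singles out a centre of the window that does not depend on $\lambda$. We expect it to correspond, in the scaling limit of \cite{BBN}, to the random graph $G(V,1/V)$. We prove neither statement.

\section{The expansion}\label{sec-exp}

Put $b=1$ for $\qn$ and $b=2$ for $\zn$, and set $s=1/n$, $\Omega=bn$, $z=\Omega p$. We write $(n)_k=n(n-1)\cdots(n-k+1)$, and $e^{-\omega(n)}$ for a quantity that decays faster than every exponential. A multigraph $H$ has $e(H)$ edges and cycle rank $L(H)$. The \emph{majorant} of a power series is obtained by taking absolute values of its coefficients.

\subsection{Graphs and partitions}

Define $\Pi$ by
\begin{equation}\label{chi}
\chi=\frac{1+\Pi}{1-z(1+\Pi)},\qquad\text{that is,}\qquad \frac1\chi=\frac1{1+\Pi}-z .
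\end{equation}
For a finite connected simple graph $F$ with an ordered pair of roots, let
\[
\beta(F)=\sum_{F'\subseteq E(F)}(-1)^{e(F)-|F'|}\,I[\text{the roots are connected in }F'].
\]
Then $|\beta(F)|\le2^{e(F)}$, and $\beta$ is unchanged by subdivision. It vanishes unless every edge lies on a self-avoiding path between the roots, and it factorizes at bridges that separate the roots. In the expansions below we keep only $F$ with $\beta(F)\ne0$.

A \emph{map} of a rooted multigraph $H$ is a homomorphism $\varphi$ into $\qn$ or $\zn$ sending the first root to $0$. Let $h(H)$ be the number of maps divided by $\Omega^{e(H)}$. By inclusion--exclusion,
\[
\chi=\sum_F\frac{\beta(F)\,p^{e(F)}}{|\Aut F|}\,\#\{\text{injective maps of }F\},
\]
where the sum is over isomorphism classes. This converges for small complex $z$, uniformly in $n$. For a partition $P$ of $V(F)$, put $\mu(P)=\prod_{B\in P}(-1)^{|B|-1}(|B|-1)!$. M\"obius inversion gives
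\begin{equation}\label{mobius}
I[\varphi\text{ is injective}]=\sum_P\mu(P)\,I[\varphi\text{ is constant on each block of }P].
\end{equation}
Let $F/P$ be obtained by identifying the vertices of each block, keeping all edges. Call $(F,P)$ \emph{irreducible} if $e(F)\ge1$ and $F/P$ has no bridge. A bridge of $F/P$ is a bridge of $F$, so it separates the roots. Cutting at all such bridges decomposes $(F,P)$ uniquely into a chain of irreducible pairs and single vertices, and $\beta$, $\mu$, $h$ factorize. Comparison with \eqref{chi} gives
\begin{equation}\label{Pi}
\Pi=\sum_{(F,P)\text{ irreducible}}\frac{\beta(F)\mu(P)}{|\Aut(F,P)|}\,z^{e(F)}\,h(F/P).
\end{equation}

A map that uses $k$ coordinate directions has $(n)_k$ images under permutations of the coordinates. A map of a bridgeless graph cannot use a direction exactly once, so $2k\le e(F)$. Hence \eqref{Pi} is also a formal series $\Pi(z,s)=\sum_{j\ge1}\Pi_j(z)s^j$, in which only pairs with at most $2j$ edges contribute to $\Pi_j$. In particular $\Pi_1=-z^2/b$.

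\begin{lemma}[Identification]\label{ident}
Let $\sum_{j\ge0}z_js^j$ be the formal solution of $z(1+\Pi(z,s))=1$. Then $a_i=z_{i-1}/b$.
\end{lemma}

\begin{proof}
By \cite[Proposition 2.1]{HS}, for each $M$ there is a polynomial $P_M(z,s)$ with $\Pi=P_M+O(s^{M+1})$, uniformly over a range of $z$ that contains $[0,\frac12]$. In \cite[Section 2]{HS}, the expansion \eqref{expansion} is obtained by solving $z(1+P_M)=1$ order by order. Now $\Pi-P_M$ is analytic and bounded on a small disc around $z=0$, uniformly in $n$. By the two-constants theorem it is $O(s^{cM})$ on a smaller disc, with $c>0$ independent of $M$. So $[s^j]P_M=\Pi_j$ for $j<cM$.
\end{proof}

\subsection{Removing immediate reversals}

A vertex of $(F,P)$ is \emph{plain} if it has degree two, is not a root, and is a singleton of $P$. The other vertices are \emph{nodes}. A \emph{line} is a path between nodes with plain interior, and $t$ denotes the number of lines. Since $\beta(F)\neq0$, the two ends of a line are distinct vertices of $F$. A \emph{spike} is a line of length two whose ends are non-roots of degree two that together form a block of $P$. Let $\mathrm{sp}$ be the number of spikes.

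Spikes are disjoint. Contracting each of them to a plain vertex gives another irreducible pair, whose graph is still simple. The preimages of a given pair are obtained by inserting spikes at any set of plain vertices that contains the middle vertices of the existing spikes. Each insertion multiplies the term in \eqref{Pi} by $\gamma=-z^2s/b$. There are $e(F)-t$ plain vertices, so with $\zeta=z(1+\gamma)$,
\begin{equation}\label{Pi2}
\Pi=\sum_{(F,P)\text{ irreducible}}\frac{\beta(F)\mu(P)}{|\Aut(F,P)|}\,
\frac{\gamma^{\rm sp}}{(1+\gamma)^{t+\rm sp}}\,\zeta^{e(F)}\,h(F/P).
\end{equation}
Define $z(s,y)=1+s/b+(y+3/b^2)s^2+\cdots$ by $\zeta=(1-s^2y)^{-1}$. Throughout, $y$ ranges over a fixed large disc, so $z(s,y)$ is analytic for small $s$. Write
\[
\Pi(z(s,y),s)=\sum_{j\ge1}\Phi_j(y)s^j .
\]
Here $\Phi_1=-1/b$, and $\Phi_2$ does not depend on $y$.

\subsection{Pairs with many lines}

For a map $\varphi$ of $F$, call a vertex \emph{shared} if another vertex has the same image. Let $R$ be the number of shared vertices. Let $\sum^*$ denote the sum over connected simple graphs $F$ with one root, and over their maps $\varphi$, with weight $n^{-e(F)}/|\Aut F|$.

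Choosing a spanning tree bounds $\sum^*$ by the following \emph{tree encoding}.
\begin{itemize}
\item Sum over plane trees with $v$ vertices, with weight $2^v/\prod_xk_x!$, where $k_x$ is the number of children of $x$.
\item Average over maps of the tree with independent uniform steps.
\item Add $L=L(F)$ edges, each of weight $1/n$, between vertices with adjacent images.
\end{itemize}
Two sites have at most two common neighbours, so $v$ sites span at most $Cv^{3/2}$ edges. The last step therefore has total weight at most
\begin{equation}\label{extra}
U^L/L!,\qquad U=(Rv+Cv^{3/2})/n .
\end{equation}

\begin{lemma}[Rare Maps]\label{rare}
For fixed $K,\epsilon>0$, we have $\sum^*I[e(F)\le Kn,\ R+L(F)>\epsilon n]=e^{-\omega(n)}$.
\end{lemma}

\begin{proof}
Here $C$ depends only on $K$. Let $\delta$ be much smaller than $\epsilon$. If $R\le\delta n$, then $L>\epsilon n/2$, and by \eqref{extra} the contribution is at most $C^n(C\delta/\epsilon)^{\epsilon n/2}$.

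Suppose $R>\delta n$, and bound the sum of \eqref{extra} by $C^n$. Let $\Delta$ be large. Trees in which more than $\delta n/8$ vertices have a parent with over $\Delta$ children contribute at most $C^n(e/\Delta)^{\delta n/8}$.

For any other tree, reveal the steps one at a time. At least $\delta n/2$ of them are \emph{repeats}, meaning that they land on an occupied site. Call an occupied site \emph{crowded} once it has $n^{3/4}$ occupied neighbours, and \emph{busy} once it carries $n^{1/8}$ vertices. There are at most $Cn^{3/4}$ crowded sites and $Cn^{7/8}$ busy sites. Call a step \emph{lucky} if it lands on a busy site, or is a repeat made from a site that is not crowded. Given the past, this has probability at most $Cn^{-1/8}$.

If there are $\ell$ lucky steps, then at most $Cn^{7/8}+\ell$ vertices end up on crowded sites. Counting repeats gives $\delta n/2\le\ell+\delta n/8+\Delta(Cn^{7/8}+\ell)$. So $\ell\ge\delta n/(4\Delta+4)$ for large $n$, which has probability $e^{-\omega(n)}$. Taking $\delta$ small and then $\Delta$ large proves the lemma.
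\end{proof}

The weights $\mu(P)$ can be factorially large. The next lemma shows that they cancel when the sum is truncated by the number of lines.

\begin{lemma}[Many Lines]\label{many}
Fix $K,\epsilon>0$.

(a) For $|z|\le2$, the pairs with $t>\epsilon n$ and $e(F)\le Kn$ contribute $e^{-\omega(n)}$ to \eqref{Pi}.

(b) In either \eqref{Pi} or \eqref{Pi2}, the pairs with $t>t_0$ contribute $j!\,e^{-\omega(j)}$ to $\Phi_j(y)$, uniformly in $t_0\ge\epsilon j$.
\end{lemma}

\begin{proof}
Fix $F$, a map $\varphi$, and the union $S$ of the non-singleton blocks of $P$. This determines the lines. Let $W(x)=\sum\mu(P)x^{\rm sp}$, summed over irreducible $P$ with this $S$ on whose blocks $\varphi$ is constant. We claim that $|W(x)|\le C^{e(F)}$ for $|x|\le1$.

Expand $x^{\rm sp}=(1+(x-1))^{\rm sp}$ over sets of spikes. Expand the indicator of irreducibility over sets of bridges of $F$ that no block may straddle. This gives at most $4^{e(F)}$ terms. In each, we must sum $\mu(P)$ over partitions without singletons of some $S'\subseteq S$, with blocks monochromatic in a fixed colouring. (The colour of a vertex is its image together with its position relative to the chosen bridges.) By \eqref{mobius}, this sum is
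\[
\sum_{S''\subseteq S'}(-1)^{|S'\setminus S''|}\,I[\text{the colouring is injective on }S''],
\]
and the claim follows.

If $W\ne0$ then $|S|\le R$. Also, $F$ has at most $2L(F)$ vertices of degree three or more, so $t\le R+3L(F)+1$. Part (a) now follows from Lemma~\ref{rare}.

For (b), group the maps into orbits. An orbit with $k$ directions and $e$ edges contributes $s^{e-k}\prod_{i<k}(1-is)/|\Aut F|$ times a function bounded by $C^e$ for small complex $s$. Only $k\le j$ and $e\le2j$ matter. Evaluating the majorant at $s=1/j$ bounds the coefficient of $s^j$ by $C^jj^j(2j)_k(2j)^{-e}/|\Aut F|$. Now apply Lemma~\ref{rare} in dimension $2j$.
\end{proof}

\subsection{Diagrams}

A \emph{diagram} $D=(F,P)$ is an irreducible pair whose lines have length at most three. Lines of length three are \emph{free}. Every irreducible pair comes from a diagram by adding $\ell_f\ge0$ edges to each free line $f$; call the resulting quotient graph $D_\ell$. This stretching preserves $\beta,\mu,t$ and $\rm sp$. So \eqref{Pi} and \eqref{Pi2} become sums over $D$, with factor $1/|\Aut D|$, and over $\ell$. Let $D$ have $m\le3t$ edges and $N$ free lines, and put $L(D)=L(F/P)$.

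\begin{lemma}[Counting]\label{count}
Consider simple graphs $F$ with at most $v$ vertices and edges, with up to four marked vertices, a partition $P$, and a cyclic order on each block. Up to isomorphism, at most $C^vv^L$ of these have $F/P$ connected of cycle rank $L$. Consequently $\sum|\beta\mu|/|\Aut D|\le C^tt^L$, where the sum is over diagrams with $t$ lines and $L(D)=L$.
\end{lemma}

\begin{proof}
Join the vertices of each block by a directed path that follows the cyclic order. Extend these paths to a spanning tree using edges of $F$. There are $C^v$ such decorated trees, and $\binom{v^2}L\le e^vv^L$ choices for the other edges. Finally, $|\mu(P)|$ is the number of choices of cyclic orders.
\end{proof}

Let $(\theta_e)$ be a uniform random circulation on $F/P$, with values in $\mathbb R/2\pi\mathbb Z$ for $\zn$ and in the subgroup $\{0,\pi\}$ for $\qn$. Take $n$ independent copies and let $d_e$ be the average of their values of $\cos\theta_e$. These quantities are constant along lines. Fourier inversion gives $h(D_\ell)=\E\prod_ed_e\prod_fd_f^{\ell_f}$. For a set $B$ of edges of $D$, and $v\in\mathbb C^N$, put
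\[
Z_B(v)=\E\Big[\prod_{e\in B}\cos\theta_e\;e^{-\sum_fv_f(1-\cos\theta_f)}\Big],\qquad Z=Z_\varnothing .
\]
Grouping the $m$ edges according to the coordinate they use, we obtain
\[
\sum_\ell h(D_\ell)\prod_f\frac{e^{-nv_f}(nv_f)^{\ell_f}}{\ell_f!}
=\sum_\pi(n)_k\,n^{-m}\,Z(v)^{n-k}\prod_{B\in\pi}Z_B(v).
\]
Here $\pi$ runs over partitions of the edges, and $k=|\pi|$.

Suppose $N\ge1$. Write $v=w\sigma$, with $\sigma$ in the simplex $\sum\sigma_f=1$ of volume $1/(N-1)!$. Put $A_\sigma(w)=-\log Z(w\sigma)=w+O(w^2)$. Integrating against $n^Ne^{nw(1-1/\zeta)}dv$ gives
\begin{equation}\label{laplace}
\sum_\ell\zeta^{e(D_\ell)}h(D_\ell)=\sum_\pi n^{N+k-m}\int d\sigma\int_0^\infty
a(s,w)\,w^{N-1}\prod_{B\in\pi}\frac{Z_B(w\sigma)}{Z(w\sigma)}\;e^{-nA_\sigma(w)}\,dw,
\end{equation}
where $a(s,w)=\zeta^{m-N}e^{nw(1-1/\zeta)}\prod_{i<k}(1-is)$. The same formula holds with $z$ in place of $\zeta$.

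When the edge weight is a series $1+O(s)$, \eqref{laplace} is an identity of formal series in $s$, with the integral over $w$ replaced by its expansion from Watson's lemma:
\begin{equation}\label{watson}
\int_0^\infty G(w)e^{-nA_\sigma(w)}dw=\sum_{i\ge1}(i-1)!\;s^i\,\Res_{w=0}\frac{G(w)}{A_\sigma(w)^{i}} .
\end{equation}
Indeed, both sides of \eqref{laplace} arise from integrating the same power series in $w$ term by term against $e^{-nw}$. This converges formally because $A_\sigma(w)-w=O(w^2)$.

\begin{lemma}[Cost of Loops]\label{loops}
Let $H\subseteq F/P$ be a union of lines, let $v\ge0$, and let $v(H)=\sum_{f\subseteq H}v_f$. If $2m\le n'\le n$ are integers, then
\[
\sum_\pi n^{k-m}\prod_{B\in\pi}Z_B(v)\le2^m\,e^{n'v(H)}\,(n')^{-L(H)} .
\]
The bound improves by a factor $3/n'$ for each component of $H$ that is a cycle of length other than two.
\end{lemma}

\begin{proof}
In one dimension, give each edge of $B$ one random step, and each free line $f$ a further Poisson$(v_f)$ number of steps. Then $Z_B(v)$ is the probability that the increments sum to zero around every cycle. It is at most the probability $Z_B^H$ that they do so around the cycles of $H$, and $Z^H_\varnothing\ge e^{-v(H)}$. Since $n^{k-m}\le2^m(n')_k(n')^{-m}$, the left side is at most $2^me^{n'v(H)}$ times
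\[
\sum_\pi(n')_k(n')^{-m}(Z^H_\varnothing)^{n'-k}\prod_BZ_B^H .
\]
This is the probability that all cycles of $H$ close in dimension $n'$, when each edge carries one step and $f$ carries Poisson$(n'v_f)$ more. The components of $H$ are independent. The step on each edge outside a spanning forest is forced, which costs $1/n'$. Finally, a walk with one step, or with at least three, closes with probability at most $3/(n')^2$.
\end{proof}

\section{Proof of Theorems~\ref{thm-cube} and~\ref{thm-lattice}}\label{sec-coef}

\subsection{The dominant diagrams}

Two edges of a bridgeless graph are \emph{in series} if every cycle through one passes through the other. This is an equivalence relation, and its classes in $F/P$ are unions of lines. Each $\theta_e$ is uniform, $\cos\theta_e$ is constant on a class, and any two angles from different classes are independent. The \emph{weight} of a class is the sum of $\sigma_f$ over its free lines. Let $\bar\sigma$ be the largest weight, and put $\eta=\min(1-\bar\sigma,\frac12)$.

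When $\eta=0$, the function $A_\sigma$ equals $A_0(w)=w-\log\cosh w$ for $\qn$, and $A_0(w)=w-\log I_0(w)$ for $\zn$. For a large integer $j$, we use the following parameters.
\[
\begin{array}{c|ccccc}
&\rho&\Lambda&\Lambda_*&\lambda_j&\alpha_j\\ \hline
\qn&\log2&2-\log(\eta+1/j)&2+\log j&(j\log j)^{1/2}&(j+1)!\,\rho^{-j}\log(j+1)\\
\zn&|u_*|&1&1&1&(j+1)!\,\rho^{-j}j^{-1/2}
\end{array}
\]

\begin{prop}[Contours]\label{contour}
There are absolute constants $c,C>0$ with the following property. For every diagram, every $\sigma$ and all large $j$, there is a contour around $0$ of length at most $C\lambda_j$. On and inside it, $A_\sigma$ is analytic and vanishes only at $0$. On it,
\[
|w|\le C\Lambda,\qquad|w|-\Re w\le C,\qquad|Z(w\sigma)|\ge c,\qquad|A_\sigma(w)|\ge\rho+c\eta\Lambda-2/j .
\]
\end{prop}

This is proved in Section~\ref{sec-contour}. It implies that one loop dominates.

\begin{prop}[One Loop]\label{oneloop}
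Uniformly in $y$,
\[
\Phi_j(y)=-\tfrac12(j+1)!\,\Res_{w=0}\frac{w}{A_0(w)^{j+2}}+O\big(j!\,\rho^{-j}\lambda_j\Lambda_*^3\big).
\]
\end{prop}

\begin{proof}
We use \eqref{Pi2}. Fix a small $\epsilon>0$; the constants $c,C$ below do not depend on it. By Lemma~\ref{many}, we may restrict to $t\le\epsilon j$. If $N=0$, the absolute values of the coefficients of $h$ sum to at most $m^m$. By Lemma~\ref{count}, such diagrams contribute at most $C^jj^{4\epsilon j}$, which is negligible. So let $N\ge1$.

\smallskip\noindent\emph{Step 1: extracting the coefficient.}
Absorb $\gamma^{\rm sp}(1+\gamma)^{-t-\rm sp}$ into $a(s,w)=\sum_ra_r(w)s^r$. Since $n(1-1/\zeta)=sy$, the majorant of $a$ at $s=C/j$ is at most $C^tj^{-\rm sp}$ on the contour. Put $J=j+N+k-m$, so that $|J-j|\le3t$. By \eqref{watson}, the coefficient of $s^j$ for given $\pi,\sigma$ is
\[
\sum_{r<J}\frac{(J-r-1)!}{2\pi\ii}\oint a_r(w)\,w^{N-1}\prod_B\frac{Z_B(w\sigma)}{Z(w\sigma)}\;\frac{dw}{A_\sigma(w)^{J-r}} .
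\]
We have $(J-r-1)!\le(J-1)!\,(C/j)^r$ and $(J-1)!\le C^t(j-1)!\,j^{N+k-m}$. The Taylor coefficients of $e^{\sum v_f}Z_B(v)$ are nonnegative, so $|Z_B(w\sigma)|\le e^{|w|-\Re w}Z_B(|w|\sigma)$. Apart from the factor $\beta\mu/|\Aut D|$, the contribution of $D$ is therefore at most
\begin{equation}\label{step1}
C^t(j-1)!\,\rho^{-j}\lambda_j\,j^{-\rm sp}\int d\sigma\;j^N\Lambda^{N-1}e^{-cj\eta\Lambda}
\sup_{0\le x\le C\Lambda}\sum_\pi j^{k-m}\prod_BZ_B(x\sigma).
\end{equation}

\noindent\emph{Step 2: beads.}
Split the integral according to the class of largest weight, and let this class consist of $\nu$ lines. Removing their edges and interior vertices leaves $\nu$ bridgeless components, arranged in a ring. We call them \emph{beads}.

A block of nodes containing no root has degree at least three in $F/P$, and at least four unless it is a singleton. So a rootless bead contains a cycle. If it has cycle rank one, it is a cycle passing through one or two such blocks. With two blocks, both are singletons, and the length is at least three because $F$ is simple. With one block, length two means that the bead is a spike.

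Apply Lemma~\ref{loops} to the union $H$ of the beads, with $n=j$ and $n'=\lceil c'j\rceil$. Since $v(H)\le C\eta\Lambda$, we can choose $c'$ so that $e^{n'v(H)}\le e^{cj\eta\Lambda/2}$. The condition $2m\le n'$ holds for small $\epsilon$. Up to constants, a bead of cycle rank $L$ then gains a factor $j^{-L}$. A rootless bead of rank one gains $j^{-2}$; for spikes this uses the factor $j^{-\rm sp}$.

Suppose $N'\ge1$ free lines lie outside the class. Their total weight $\eta'\in[\eta,2\eta]$ has density at most $(\eta')^{N'-1}/(N'-1)!$ under $d\sigma$. Also $(j\Lambda\eta')^{N'-1}/(N'-1)!\le C^{N'}e^{cj\eta\Lambda/4}$. Hence
\[
\int d\sigma\,j^N\Lambda^{N-1}e^{-cj\eta\Lambda/2}\le C^t(j\Lambda_*)^{N-N'}\int_0^1je^{-cj\eta'/8}d\eta'\le C^t(j\Lambda_*)^{\nu}.
\]
The final bound is immediate if $N'=0$.

\smallskip\noindent\emph{Step 3: summing over diagrams.}
Replace $|\mu(P)|$ by a sum over cyclic orders. A diagram with cyclic orders and a chosen class is determined by its sequence of beads, with their roots and points of attachment, and by the lengths of the $\nu$ lines. By counting degrees, a bead of rank $L$ has at most $3L+1$ lines. By Lemma~\ref{count}, there are at most $C^{L+1}L!$ such beads. Distribute the factor $C^t|\beta(F)|$ among the beads. For small $\epsilon$ we have $\sum_{2\le L\le\epsilon j}C^LL!\,j^{-L}=O(j^{-2})$. Including one factor $j\Lambda_*$ for each bead, the sum over the choices of one bead is
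\[
\begin{array}{ll}
O(\Lambda_*/j)&\text{if it has no root,}\\
O(\Lambda_*)&\text{if it has a root and a cycle,}\\
O(j\Lambda_*)&\text{if it has a root and no cycle.}
\end{array}
\]
At most two beads have roots. So the total is $O((j-1)!\,\rho^{-j}\lambda_j\,j\Lambda_*^3)$, except for rings made of exactly two beads without cycles. In that case $F$ is a cycle through two distinct roots, and all blocks of $P$ are singletons.

\smallskip\noindent\emph{Step 4: the cycle.}
Here $\beta(F)=-1$, and these pairs contribute
\[
-\frac{\sum_{\ell\ge3}(\ell-1)\zeta^\ell\,\E d^\ell}{2(1+\gamma)^2}
=-\frac{\E\big[(1-\zeta d)^{-2}-2(1-\zeta d)^{-1}+1-\zeta^2d^2\big]}{2(1+\gamma)^2}
\]
to \eqref{Pi2}. As in \eqref{laplace}, $\E(1-\zeta d)^{-N}=(n/\zeta)^N\int w^{N-1}e^{syw-nA_0(w)}dw$ for $N=1,2$. Expand as in Step 1. The term with $N=2$ and $r=0$ is the stated main term, and the others are $O(j!\,\rho^{-j}\lambda_j\Lambda_*^2)$.
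\end{proof}

\subsection{The coefficients of the threshold}

By Lemma~\ref{ident}, we must solve $\sum_j\Phi_j(y)s^j=1/z(s,y)-1$. The terms of order $s$ cancel. Dividing by $s^2$ gives
\[
y=y_0+\sum_{j\ge1}\Psi_j(y)s^j,\qquad\Psi_j=-\Phi_{j+2}+O(C^j),
\]
with $y_0=-\Phi_2-2/b^2$. Let $y(s)=\sum y_js^j$ be the solution.

We evaluate the residue in Proposition~\ref{oneloop}. On the cube, the inverse of $A_0$ is $w(u)=-\frac12\log(2e^{-u}-1)$. It differs from $-\frac12\log(1-u/\rho)$ by a function analytic in $|u|<6$. So
\begin{equation}\label{rescube}
\Res_{w=0}wA_0(w)^{-J}=\tfrac J2[u^J]w(u)^2\sim\tfrac14\rho^{-J}\log J .
\end{equation}
On $\zn$ we use the contour $\Gamma$ of Section~\ref{sec-zn}. On it $|A_0|>\rho$, except at $w_*$ and $\bar w_*$. It passes through $w_*$ in the direction $-(1+\ii)$. Bessel's equation gives $A_0'(w_*)=0$ and $A_0''(w_*)=1/w_*$, and $\Re[(1+\ii)^2/(w_*u_*)]>0$. The saddle-point method gives
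\begin{equation}\label{reslattice}
\Res_{w=0}wA_0(w)^{-J}=-\sqrt{2/(\pi J)}\,\Big(\Im\big[w_*^{3/2}u_*^{1/2-J}\big]+O(\rho^{-J}J^{-1/2})\Big).
\end{equation}

In both cases $\Phi_j(y)=O(\alpha_j)$. By Cauchy's estimate, every Taylor coefficient of $\Psi_j$ at $y_0$ is at most $C\alpha_{j+2}$ in modulus. So $y(s)-y_0$ is dominated coefficientwise by the solution $Y$ of
\[
Y=\frac{S}{1-Y},\qquad S=C\sum_{j\ge1}\alpha_{j+2}s^j,
\]
and $y(s)-y_0-\sum\Psi_j(y_0)s^j$ is dominated by $Y-S$.

We now use a theorem of Bender \cite{Be}. If $S_{j-1}=o(S_j)$ and $\sum_{0<i<j}S_iS_{j-i}=O(S_{j-1})$, then $[s^j]f(s,S(s))=\partial_2f(0,0)S_j+O(S_{j-1})$ for every $f$ analytic at $(0,0)$. These hypotheses hold here, and $Y$ is an analytic function of $S$. Hence $y_j=\Psi_j(y_0)+O(\alpha_{j+1})$. Moreover $z(s,y(s))-z(s,y_0)-s^2(y(s)-y_0)$ is dominated by $Cs^3Y/((1-Cs)(1-Y))$. Therefore
\[
z_j=-\Phi_j(y_0)+O(\alpha_{j-1}).
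\]
Insert Proposition~\ref{oneloop}, with \eqref{rescube} or \eqref{reslattice}, and use $a_i=z_{i-1}/b$. This proves Theorems~\ref{thm-cube} and~\ref{thm-lattice}. \qed

\section{Proof of Theorem~\ref{thm-window}}\label{sec-window}

In this section the graph is $\qn$, so $\rho=\log2$, and $p=p_c$. By \eqref{expansion}, $z_c=np_c$ equals $z(1/n,y_c)$ with $y_c\to y_0$. We fix a small $\delta>0$, then a large $K$, then a small $\epsilon$. Put $T=\lfloor Kn\rfloor$ and $j_0=\lfloor\rho n\rfloor$. Let $\Pi^{\le T}$ be the Taylor polynomial of degree $T$ of $\Pi$ in the variable $z$. We compare it first with the series in $1/n$, and then with $\Pi$ itself.

\subsection{The Taylor polynomial and the series}

\begin{prop}\label{series}
With an absolute constant $C_1$,
\[
\Pi^{\le T}(z_c)=\sum_{j\le j_0}\Phi_j(y_c)n^{-j}+O(V^{-1+C_1\delta}).
\]
\end{prop}

\begin{proof}
We use \eqref{Pi} on both sides. By Lemma~\ref{many}, we may discard pairs with $t>\epsilon n$; on the right these occur only for $j\ge\epsilon n/2$. Diagrams with $N=0$ are analytic for small $s$, and truncating them costs at most $n^{4\epsilon n}(C/n)^{j_0}$ in total.

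For the other diagrams we use \eqref{laplace} with edge weight $z$. Constants $C$ may now depend on $\delta$ and $K$, but not on $\epsilon$. Lemma~\ref{loops}, with $n'=2m$, gives
\begin{equation}\label{crude}
\sum_\pi n^{k-m}\prod_BZ_B(x\sigma)\le C^tt^{-L(D)}\qquad(0\le x\le C).
\end{equation}
Also $h(D_\ell)\le n^{-L(D)}\le t^{-L(D)}$. By Lemma~\ref{count}, it suffices to bound the error for each $D$ by
\begin{equation}\label{target}
C^t\,t^{-L(D)}\,\frac{n^N}{N!}\,V^{-1+O(\delta)},
\end{equation}
since the sum of these bounds over $t\le\epsilon n$ is $V^{-1+O(\delta)}$ for small $\epsilon$.

Put $r_0=\rho-\delta$. We show in Section~\ref{sec-cube} that $A_\sigma$ has an inverse $w_\sigma(u)$ on $|u|<\rho-\delta/3$, bounded by a constant depending only on $\delta$. At $z=z_c$, the derivation of \eqref{laplace} describes a positive measure on pairs $(\ell,v)$. We replace the restriction $e(D_\ell)\le T$ by $w\le w_\sigma(r_0)$. The difference lies in three regions.
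\begin{itemize}
\item $w\le w_\sigma(r_0)$ and $e(D_\ell)>T$. Given $v$, the sum $\sum\ell_f$ is Poisson with mean $nw$. For large $K$, this region gains a factor $2^{-n}$.
\item $w>4K$ and $e(D_\ell)\le T$. Given $\ell$, the variable $nw/z_c$ has a gamma distribution with shape at most $T$. Again we gain $2^{-n}$.
\item $w_\sigma(r_0)<w\le4K$. Here $Z(w\sigma)\le e^{-r_0}$, and we use \eqref{crude}.
\end{itemize}
Each region contributes at most \eqref{target}.

In the remaining integral, substitute $w=w_\sigma(u)$ and expand $a(s,w)=\sum a_r(w)s^r$. If $f=\sum f_iu^i$ is analytic and bounded by $1$ on $|u|\le\rho-\delta/2$, then for all $I\le(\rho+\delta)n$,
\[
\Big|\int_0^{r_0}f(u)e^{-nu}du-\sum_{i<I}f_i\,i!\,n^{-i-1}\Big|\le e^{-I+O(\delta n)} .
\]
To see this, note that $\int_0^{r_0}u^ie^{-nu}du=I[i\le r_0n]\,i!\,n^{-i-1}+O(r_0^ie^{-r_0n})$, and that $|f_i|\,i!\,n^{-i-1}\le e^{-i+O(\delta n)}$ for $i\le(\rho+\delta)n$.

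Truncation at total order $j_0$ corresponds to $I=j_0+N+k-m-r$. For bounded $w$ we have $\sum_r\sup_w|a_r(w)|(e/n)^r\le C^t$ and $|Z_B(w\sigma)|\le CZ_B(C\sigma)$. With \eqref{crude}, the error is again at most \eqref{target}.
\end{proof}

\subsection{Long cycles}

Call $(F,\varphi)$ \emph{closed} if identifying the vertices of $F$ that have the same image gives a bridgeless multigraph. Then all leaves are shared, so $F$ has $O(R+L)$ vertices of degree other than two, where $L=L(F)$.

We consider only graphs with at most $8T$ edges. Call a weight $W(F,\varphi)\ge0$ \emph{mild} if $W\le C^n$ always, and $W\le e^{o_\epsilon(1)n}$ when $R+L\le\epsilon n$. Here $o_\epsilon(1)\to0$ as $\epsilon\to0$. For example, the number of ways to attach labels from a fixed finite set to $O(R+L+1)$ vertices or edges is mild.

By Fourier inversion, an $\ell$-step simple random walk on the cube is at a given site with probability at most
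\begin{equation}\label{walk}
2V^{-1}(1+e^{-2\ell/n})^n\le V^{-1+\delta/2}\qquad(\ell\ge T/3).
\end{equation}

\begin{lemma}[Closed Maps]\label{closed}
For a mild $W$, the sum $\sum^*W$ over closed $(F,\varphi)$ with $e(F)\le8T$ is at most $V^\delta$. The part with $e(F)>T$ is at most $V^{-1+\delta}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{rare}, we may assume $R+L\le\epsilon n$. In the tree encoding, the tree has at most $2\epsilon n$ leaves, so there are $e^{o_\epsilon(1)n}$ plane trees. The factor $2^v$ is not needed, since $\Omega=n$. By \eqref{extra}, the added edges have total weight $e^{o_\epsilon(1)n}$. This proves the first claim.

A uniform even subgraph of a bridgeless multigraph contains each edge with probability $\frac12$. So if $e(F)>T$, some even subgraph of the image has more than $T/2$ edges, and its steps sum to zero. Its part in the spanning tree has at least $T/3$ edges. That part is determined by its vertices of odd degree, of which there are at most $R+2L$. Its steps sum to a vector with at most $L$ nonzero coordinates. There are $e^{o_\epsilon(1)n}$ choices for the part and the vector, and \eqref{walk} applies to each.
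\end{proof}

Let $\tau_T$ be the largest probability that two given sites are joined by an open self-avoiding path with more than $T$ edges. Following \cite{HN}, we bound it by non-backtracking walk. By \cite{FH} (see also \cite{HN}), there is $m_0=O(n\log n)$ such that the $m_0$-step non-backtracking walk is at any given site with probability at most $4/V$. Since $(n-1)p_c=1+O(n^{-2})$, the BK inequality shows that paths of length at least $m_0$ contribute at most $5\chi/V$. By \eqref{walk}, shorter paths contribute $n^{O(1)}V^{-1+\delta/2}$. Hence
\begin{equation}\label{long}
\tau_T\le6\chi/V .
\end{equation}

\subsection{The Taylor polynomial and the lace expansion}

We need the following facts about the Hara--Slade lace expansion. They hold at $p_c$ for small $\lambda$; see \cite{B2} and \cite[Sections 3 and 4.1]{HS}. In this subsection $N$ is the order in that expansion.

\smallskip\noindent(L1) We have $\Pi=\sum_{N\ge0}(-p)^N\sum\mathbb P(E)$. The inner sum is over directed edges $(\mathsf u_i,\mathsf v_i)$, $0\le i<N$, called \emph{marked} edges, and over a site $\mathsf u_N$. The event $E$ concerns $N+1$ independent configurations $\omega$, called \emph{levels} $0,\dots,N$. Put $\mathsf v_{-1}=0$.

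\smallskip\noindent(L2) Let $B_i$ be the set of sites on open self-avoiding paths from $\mathsf v_{i-1}$ to $\mathsf u_i$ in level $i$, with $B_{N+1}=\varnothing$. Let $\cB(\omega)$ be the union over $i$ of the open self-avoiding paths from $\mathsf v_{i-1}$ to $\{\mathsf u_i\}\cup B_{i+1}$ in level $i$. Then $E$ holds for $\omega$ if and only if it holds for $\cB(\omega)$.

\smallskip\noindent(L3) If $E$ holds, there is a \emph{witness}. For $N=0$ it consists of two edge-disjoint open paths from $0$ to $\mathsf u_0$. Otherwise it consists of the marked edges, sites $\mathsf w_i,\mathsf t_i,\mathsf z_i$, and open paths, edge-disjoint within each level, joining the pairs below. In level $i$ we write $\mathsf v=\mathsf v_{i-1}$, $\mathsf z'=\mathsf z_{i+1}$, and drop the index $i$.
\[
\begin{array}{ll}
i=0:&\mathsf{vu,\ vw,\ wu,\ wz'};\\
0<i<N:&\mathsf{vt,\ tz,\ tw,\ zu,\ wu,\ wz'}\quad\text{or}\quad\mathsf{vw,\ wt,\ tz,\ tu,\ zu,\ wz'};\\
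i=N:&\mathsf{vt,\ tz,\ tu,\ zu}.
\end{array}
\]

\noindent(L4) The two-point function $\tau$ satisfies $\tau*\tau*\tau(x)\le\delta_{0,x}+O(n^{-1}+\lambda^3)$.

\begin{prop}\label{lace}
$|\Pi(z_c)-\Pi^{\le T}(z_c)|\le C\chi^2/V+o(V^{-1/3})$, with $C$ absolute.
\end{prop}

\begin{proof}
Regard the levels as disjoint copies of $\qn$, with each marked edge joining $\mathsf u_i$ in level $i$ to $\mathsf v_i$ in level $i+1$. A connected subgraph containing the origin of level $0$, with its projection to $\qn$, is then a pair $(F,\varphi)$ with some edges marked. We count marked edges in all sizes. A witness is closed. It has a shared vertex $\mathsf z_i$ in each level $i\ge1$, so $N\le R$ for any graph that contains it.

Expand $I[E]=\sum_{H\subseteq\omega}c(H)$ by inclusion--exclusion. Keeping only the $H$ of size at most $T$ gives $\Pi^{\le T}$. By (L2), $c(H)=0$ unless $H=\cB(H)$. So the truncation is exact unless $\cB(\omega)$ has size greater than $T$, and the error is at most
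\begin{equation}\label{laceerr}
\sum_Np^N\sum\E\Big[\Big(I[E]+\sum_{H\subseteq\omega,\ {\rm size}\le T}|c(H)|\Big)\,I[\text{size of }\cB(\omega)>T]\Big].
\end{equation}

\noindent\emph{Small graphs.}
Start from an open closed graph that contains a witness. We can add all of $\cB(\omega)$ to it by successive \emph{ears}. An ear is an open path of new edges that starts in the current graph and ends at a site of its image. We first add the paths to the $\mathsf u_i$, and then those to the $B_{i+1}$. Adding an ear preserves closedness. If $c(H)\ne0$, then $H$ contains a witness and equals $\cB(H)$, so it is closed.

Apply this to each $H$ in \eqref{laceerr}, and to a witness of size at most $T$ if there is one. We reach an open closed graph $H'$ that either has size in $(T,2T]$, or has size at most $T$ and an ear longer than $T$.

Cut $H'$ into segments at its shared vertices, its vertices of degree other than two, and the $\mathsf u_i,\mathsf v_i$. There are $O(R+L+1)$ segments. By (L2), on subsets of $H'$ the event $E$ depends only on which segments are wholly present. Hence $1+\sum_{H\subseteq H'}|c(H)|$, summed over the choice of marked edges and $\mathsf u_N$, is a mild weight. Since $z_c^{8T}$ is bounded, Lemma~\ref{closed} and \eqref{long} bound this part of \eqref{laceerr} by $O(V^{-1+\delta}+V^\delta T^2\tau_T)=o(V^{-1/3})$.

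It remains to bound the probability that there is a witness of size greater than $T$.

\smallskip\noindent\emph{Bounds on ladders.}
By the BK inequality, each path of a witness may be replaced by a factor $\tau$. The resulting graph is a ladder, whose two rails start at $0$ and end at $\mathsf u_N$. In it, each level of the second type has one vertex replaced by the triangle $\mathsf{tzu}$.

Define the value of such a graph as the sum over the positions of all vertices but one, maximized over translations of the individual factors. For a connected subgraph, the value of the whole is at most the value of the subgraph times the value of the graph in which it is contracted. By (L4), a cycle of at most three factors $\tau$ has value at most $2$, and $O(n^{-1}+\lambda^3)$ if it includes a marked edge. A cycle of four factors, or a bridge, has value $O(\chi)$. Contract the triangles, and then contract the ladder one rung at a time from either end. For small $\lambda$, the values are summable over $N$ and over the types of the levels.

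\smallskip\noindent\emph{Large witnesses with no path longer than $T$.}
Let $H_i$ consist of levels $0,\dots,i$ of the witness, without the path $\mathsf w_i\mathsf z_{i+1}$. It is closed. For the first $i$ at which its size exceeds $T$, the size is at most $8T$. The number of ways to view a given graph as such an $H_i$ is mild. The rest of the ladder, with $H_i$ contracted, has total value $O(1)$. By Lemma~\ref{closed}, the contribution is $O(V^{-1+\delta})$.

\smallskip\noindent\emph{Witnesses with a path longer than $T$.}
Bound the factor of that path by $\tau_T$, and delete it. Contract the intact triangles, and then contract from both ends towards the gap. If a rail was deleted, a bridge remains. If a rung was deleted, a cycle of four factors remains. If a side of a triangle $\mathsf{tzu}$ was deleted, what remains contains a cycle of four factors whose contraction leaves a cycle of three. In each case we lose one factor $O(\chi)$, and all but at most two marked edges still give small factors. Summing over $N$, the types and the deleted path gives $O(\chi\tau_T)=O(\chi^2/V)$.
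\end{proof}

\subsection{Conclusion}

Let $\tilde y(s)=\sum_{j\le j_0}y_js^j$ and
\[
G(s,y)=\Big(1+\sum_{j\le j_0}\Phi_j(y)s^j\Big)^{-1}-z(s,y).
\]
Recall that $\Phi_j=O(\alpha_j)$ and $y_j=O(\alpha_{j+2})$. For $|s|\le2/n$ and $|y-y_0|\le1$, this gives $\tilde y(s)=y_0+O(1/n)$ and $G(s,y)=-s^2(y-y_0)+O(n^{-3})$.

The functions $G(s,\tilde y(s))$ and $z(s,\tilde y(s))-\sum_{j\le j_0}z_js^j$ are bounded on this disc, and vanish to order $j_0$ at $s=0$. By the Schwarz lemma, both are $O(2^{-j_0})=o(V^{-1/3})$ at $s=1/n$. On the other hand, \eqref{chi} and Propositions~\ref{series} and~\ref{lace} give
\[
G(1/n,y_c)=V^{-1/3}\big[\lambda^{-1}+O(\lambda^2)+o(1)\big].
\]
Near $y_0$ we have $\partial_yG=-(1+o(1))\,\partial_yz$. So $z(1/n,\tilde y(1/n))-z_c$ has the same asymptotics, which is \eqref{centre} for $M=j_0+1$.

The function $\psi$ is strictly concave, with its maximum at $\rho$. If $M/n\to\kappa\ne\rho$, Theorem~\ref{thm-cube} shows that $p^{(M)}-p^{(j_0+1)}$ has the sign of $\kappa-\rho$ and has size $e^{-n\psi(\kappa)+o(n)}$. For $\kappa=\rho$, this is an upper bound on its size. All claims of Theorem~\ref{thm-window} follow. \qed

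\section{Proof of Proposition~\ref{contour}}\label{sec-contour}

In this section $w=x+\ii y$, and we write $Z(w)=Z(w\sigma)=\E e^{-wX}$, where $X=\sum_f\sigma_f(1-\cos\theta_f)$. Thus $0\le X\le2$ and $\E X=1$. Write
\[
X=\bar\sigma X_0+(1-\bar\sigma)X',
\]
where $X_0=1-\cos\theta$ comes from the class of largest weight, and put $Z_0(w)=\E e^{-wX_0}=e^{-A_0(w)}$.

Write $X\preceq Y$ if $\E f(X)\le\E f(Y)$ for all convex $f$. Let $X_0'$ be an independent copy of $X_0$. Pairwise independence and Jensen's inequality show that $X'\preceq X_0'$ conditionally on $X_0$, and that
\begin{equation}\label{convex}
\bar\sigma X_0+1-\bar\sigma\ \preceq\ X\ \preceq\ X_a:=aX_0+(1-a)X_0'\qquad\text{for }\max(\bar\sigma,\tfrac12)\le a\le1 .
\end{equation}
For the upper bound, note that the vector of class weights is a convex combination of permutations of $(a,1-a,0,\dots,0)$.

Let $\cR_r=\{e^{-u}:|u|\le r\}$, with $r<\pi$. Suppose $Z$ avoids the interior of $\cR_r$ on a contour, and takes the value $1$ exactly once inside. By the argument principle, $A_\sigma$ then has an analytic inverse on $|u|<r$, with values inside the contour. All our contours are symmetric about the real axis, so we consider $y\ge0$.

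\begin{lemma}[Left Half-Plane]\label{left}
Let $0\le X\le2$ and $\E X=1$.

(a) Let $y>0$, $0<\vartheta<\pi$ and $2y-\vartheta\le\pi$. If $\Im[e^{\ii\vartheta}Z(x+\ii y)]\le0$ for $x=0$, then it holds for all $x\le0$.

(b) There is an absolute $K_0$ such that $|Z(-K_0+\ii y)|>10$ for $|y|\le2.3$.
\end{lemma}

\begin{proof}
The function $\sin(yX-\vartheta)$ has the sign of $X-\vartheta/y$. So $\E e^{-xX}\sin(yX-\vartheta)\ge e^{-x\vartheta/y}\,\E\sin(yX-\vartheta)$, which gives (a). For (b), we have $\mathbb P(X\ge0.9)\ge\frac1{11}$. Hence
$|Z|\ge\E e^{K_0X}\cos(y(X-\frac32))\ge\frac1{60}e^{0.9K_0}-e^{0.82K_0}$.
\end{proof}

\subsection{The cube}\label{sec-cube}

Here $X_0$ is $0$ or $2$ with equal probability. Note that $\Lambda\ge2$ and $\eta\Lambda\le1.35$. Let $r=\log2+\eta\Lambda/20-1/j<\pi/4$. We show that $Z$ avoids $\cR_r$ on the boundary of the rectangle $[-K_0,\Lambda]\times[-\frac\pi2,\frac\pi2]$.

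On $[0,2]$ we have $\sin(\frac\pi2X-\frac\pi4)\ge(X-1)/\sqrt2$. So Lemma~\ref{left}, with $\vartheta=\pi/4$, deals with $x\le0$.

The set $\cR_r$ is convex, so its points have real part at least $e^{-r}\ge\frac12-\frac{\eta\Lambda}{40}+\frac1{2j}$. For $x\ge0$ it therefore suffices to show that
\begin{equation}\label{goal}
\Re Z\le\tfrac12-\tfrac{\eta\Lambda}{30}+\tfrac1{14j}.
\end{equation}
We use $1-e^{-a}\ge a/3$ for $0\le a\le2.7$. On the right side, \eqref{convex} gives
\[
|Z|\le\tfrac14(1+e^{-2\eta\Lambda})+\tfrac12e^{-\Lambda}\le\tfrac12-\tfrac{\eta\Lambda}6+\tfrac1{14}(\eta+\tfrac1j),
\]
which implies \eqref{goal}. On the top side, $\Re Z=\E e^{-xX}\cos(\pi X/2)$. If $\eta=\frac12$, this is at most $\frac\pi2\E(1-X)_+\le\frac\pi8$, by \eqref{convex}. If $\eta<\frac12$, condition on $X_0$. When $X_0=2$ we have $X\ge1$, $\cos(\pi X/2)\le1-X$ and $\E[X-1\mid X_0]\ge\frac12$. Hence
\[
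\Re Z\le\tfrac14(1+e^{-2\eta x})-\tfrac14e^{-2x}\le\tfrac12-\tfrac{\eta x}6-\tfrac14e^{-2x}.
\]
Either $x\ge\Lambda/4$, or $e^{-2x}\ge\Lambda e^{-\Lambda}\ge e^{-2}\eta\Lambda$. In all cases \eqref{goal} holds.

The function $Z$ is strictly decreasing on the real axis, and is not real for $0<|y|<\pi/2$. So it takes the value $1$ once. Thus $A_\sigma$ has a univalent inverse $w_\sigma$ on $|u|<r$, with values in the rectangle. Taking a fixed $j\ge3/\delta$ gives the statement used in Proposition~\ref{series}.

Our contour is the image of the circle $|u|=r-1/j$. The integral of $|w_\sigma'|^2$ over the disc is at most the area of the rectangle, and its circular means increase with the radius. By Cauchy--Schwarz, the length of the contour is $O((j\Lambda)^{1/2})$. The other claims of Proposition~\ref{contour} are immediate. \qed

\subsection{The lattice $\zn$}\label{sec-zn}

Here $Z_0(w)=e^{-w}I_0(w)$. Numerical values below are rounded, and can be checked from the power series of $I_0$ and $I_1$. At $1.2796+2.9804\ii$ we have $|I_0-I_1|<10^{-5}$ and $|(I_0-I_1)'|>0.24$, while the second derivative is at most $3$ nearby. By Rouch\'e's theorem there is a zero $w_*$ within $10^{-4}$. Then
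\[
\rho=1.6201,\qquad e^{-\rho}=0.1979,\qquad q_*:=e^{-u_*}=0.1858-0.1137\ii .
\]
Between tabulated points we use linear interpolation. On an interval of length $\Delta$, its error for a function $f$ is at most $\Delta^2\sup|f''|/8$.

Let $g(q)=\Re q+0.4|\Im q|$. This function is convex, positively homogeneous and $1.08$-Lipschitz.

\begin{lemma}[Wedge]\label{wedge}
We have $g(q-q_*)>0$ for all $q\in\cR_\rho\setminus\{q_*\}$.
\end{lemma}

\begin{proof}
Consider a ray from $q_*$ in a direction $v$ with $g(v)\le0$. On it, $g\le g(q_*)<0.24$. The boundary points $\exp(-\rho e^{\ii\phi})$ with $\pi/2\le|\phi|\le\pi$ have modulus at least $1$ and argument at most $\rho$ in absolute value. So $g>0.34$ there, and the ray misses them. For $|\phi|\le\pi/2$, the inward normal has argument $\phi-\rho\sin\phi$, of absolute value less than $0.37<\arctan0.4$. So $v$ points strictly outward at these points. The ray therefore leaves $\cR_\rho$ at $q_*$ and cannot return.
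\end{proof}

\noindent\textbf{Case 1: $\bar\sigma\le0.8$.}
We use the rectangle $[-K_0,2.6]\times[-2.3,2.3]$. By \eqref{convex}, $X^-\preceq X\preceq X^+$ for one of the two choices
\[
\text{(i)}\ \ X^-=1,\ X^+=X_{0.6};\qquad\quad\text{(ii)}\ \ X^-=0.6X_0+0.4,\ X^+=X_{0.8}.
\]
Let $Z^\pm$ be the corresponding Laplace transforms. The difference $Z-Z^-$ equals $w^2\int e^{-wv}[\E(v-X)_+-\E(v-X^-)_+]\,dv$, and likewise for $Z^+$. Hence
\[
\Big|Z(w)-\frac{Z^+(w)+Z^-(w)}2\Big|\le r(w):=\frac{|w|^2}{2x^2}\big(Z^+(x)-Z^-(x)\big),
\]
interpreted by continuity at $x=0$. On the line $y=2.3$, the resulting upper bound $g(\frac12(Z^++Z^-)-q_*)+1.08\,r$ for $g(Z-q_*)$ takes these values.
\[
\begin{array}{c|cccccc}
x&0&0.5&1&1.5&2&2.6\\ \hline
\text{(i)}&-0.129&-0.100&-0.088&-0.088&-0.094&-0.074\\
\text{(ii)}&-0.164&-0.060&-0.029&-0.030&-0.043&-0.055
\end{array}
\]
We have $|Z''|\le\E X^2e^{-xX}\le\min(1.5,1/(ex))$. So interpolation adds at most $0.051$ to $g$ on the first interval, and at most $0.025$ on the others. Thus $g(Z-q_*)<-0.003$ for $0\le x\le2.6$.

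On the right side, $|Z|\le Z_0(2.08)Z_0(0.52)<0.192$. At $w=2.3\ii$, the two discs have centres $0.731e^{-2.3\ii}$ and $0.439e^{-2.3\ii}$, and radii $0.344$ and $0.212$. So $-\arg Z(2.3\ii)\in(1.77,2.83)$. Lemma~\ref{left}(a), with $\vartheta=1.51$ and $\vartheta=1.63$, shows that $Z(x+2.3\ii)$ avoids the sector $|\arg q|<1.63$ for $x\le0$. Lemma~\ref{left}(b) covers the left side.

Hence $Z$ avoids $\cR_{\rho+c}$ on the rectangle. The argument applies to all laws satisfying (i) or (ii). These form two intersecting convex sets, and one contains $X=1$. So $Z$ takes the value $1$ once inside, as $e^{-w}$ does.

\medskip\noindent\textbf{Case 2: $\bar\sigma\ge0.8$.}
Put $t=\eta/\bar\sigma\le\frac14$ and $Z_t(w)=Z(w/\bar\sigma)=\E e^{-w(X_0+tX')}$. For real $v$ we have $|e^{wv}-1-wv|\le|w/x|^2(e^{xv}-1-xv)$. Conditioning on $X_0$ gives
\begin{equation}\label{perturb}
|e^{tw}Z_t(w)-Z_0(w)|\le Z_0(x)\frac{|w|^2}{x^2}\big(I_0(tx)-1\big)\le Z_0(x)\frac{|w|^2}{x^2}\sinh^2\frac{tx}2 .
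\end{equation}
Let $x_*=\Re w_*$ and $y_1=\Im w_*-x_*=1.7008$. The upper half of the contour $\Gamma$ has three pieces: the quarter circle from $-y_1$ to $\ii y_1$; the segment $y=x+y_1$, $0\le x\le4.5$, which passes through $w_*$; and a vertical segment down to the real axis.

We use the product $I_0(w)=\prod_k(1+w^2/j_k^2)$, where $j_1=2.4048$, $j_2=5.520$ and $j_k>(k-\frac14)\pi$. It shows that $A_0$ is analytic on and inside $\Gamma$. On the sloping segment, $A_0$ takes these values.
\[
\begin{array}{c|cccccccc}
x&0&0.25&0.5&0.75&1&x_*&1.75&2.25\\ \hline
\Re A_0&0.922&1.487&1.703&1.628&1.551&1.524&1.568&1.654\\
\Im A_0&1.701&1.424&0.940&0.658&0.567&0.549&0.558&0.553
\end{array}
\]
At $x=2.75$, $3.5$, $4.5$, the real part is $1.73$, $1.83$, $1.93$.

\smallskip\noindent\emph{The quarter circle.}
By the product formula, $\Re(I_0'/I_0)\le0$ in the left half-disc. So $\Re(A_0(w)/w)\ge1$ there. The product also gives $|\log I_0(w)|\le-\log J_0(y_1)<0.93$ and $|I_0(w)|\ge I_0(x)J_0(y)$. By \eqref{perturb}, on the circle $Z_t=e^{-tw}Z_0(1+\xi)$ with $|\xi|\le(I_0(ty_1)-1)/J_0(y_1)\le t/2$. Hence $Z_t=e^{-u}$ with $1.7\le|u|\le3.3$, and $Z_t\notin\cR_{1.69}$.

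\smallskip\noindent\emph{The segment $0\le x\le2.25$, for $t=0$.}
Let $Q(x)=(Z_0(w)-q_*)/(x-x_*)^2$, so that $Q(x_*)=-\ii q_*/w_*$. At $x=0,\ 0.5,\ x_*,\ 1.75,\ 2.25$, the table gives
\[
g(Q)=-0.076,\ -0.107,\ -0.063,\ -0.034,\ -0.019 .
\]
Taylor's formula gives $|Q''(x)|\le\frac13Z_0^{(4)}(\min(x,x_*))$, and $Z_0^{(4)}$ equals $4.375$, $1.793$, $0.464$ at $0$, $0.5$, $x_*$. So interpolation adds at most $0.05$ to $g(Q)$ on the first two intervals, and $0.006$ on the last two. Therefore $g(Z_0-q_*)<0$, except at $w_*$.

\smallskip\noindent\emph{The same segment, for $t>0$.}
The second derivatives in $x$ of $A_0$ and of $\log w-A_0$ are bounded by
\[
2\Big(|w|^{-2}+\sum_{k,\pm}|w\pm\ii j_k|^{-2}\Big).
\]
In the sum, the terms other than $|w-\ii j_1|^{-2}$ total less than $0.4$. So the bracket is at most $4.8$ throughout, $1.7$ for $x\ge1$, and $1.1$ for $x\ge x_*$. All interpolation errors in the table are thus below $0.076$, and we obtain
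\[
|Z_0(w)|\ge\tfrac16,\qquad|\arg(wZ_0(w))-y/8|\le0.42 .
\]
Also $Z_0(x)\le1/(1+x)$ on $[0,2.25]$; compare the terms of degrees $2k$ and $2k+1$ together in $e^x$ and in $(1+x)I_0(x)$. Using \eqref{perturb} and $1-e^{-tw}=2e^{-tw/2}\sinh(tw/2)$, we get
\[
Z_0-Z_t=twe^{-tw/2}Z_0\,(1+\xi),\qquad|\xi|\le\frac{3t|w|}{2(1+x)}+\frac{t^2|w|^2}{23}\le2.64\,t .
\]
So $|\arg(Z_0-Z_t)|\le|\arg(wZ_0)-ty/2|+\arcsin(2.64t)$. This bound is convex in $t$. At $t=0$ and at $t=\frac14$ it is less than $1.15$, whereas $\arctan2.5>1.19$. Hence $g(Z_t-Z_0)\le-ct$, and so $g(Z_t-q_*)\le-ct$.

\smallskip\noindent\emph{The rest of $\Gamma$.}
For $2.25\le x\le4.5$, interpolation with $Z_0''(2.25)<0.06$ gives $|Z_0(w)|\le0.196$. We have $Z_0(2.25)<0.288$ and $Z_0(3.5)<0.223$. Treating $[2.25,3.5]$ and $[3.5,4.5]$ separately shows that $\frac14Z_0(x)|w/x|^2(1-e^{-x/4})\le0.18$. By \eqref{perturb},
\[
|Z_t|\le0.196e^{-tx}+0.18(1-e^{-tx})\le0.196 .
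\]
On the vertical segment, $|Z_t|\le Z_0(4.5)<0.195$.

\smallskip
By Lemma~\ref{wedge}, we have shown that $Z_t$ avoids the interior of $\cR_{\rho+ct}$ on $\Gamma$. We have also shown that $|A_0|>\rho$ on $\Gamma\setminus\{w_*,\bar w_*\}$, as used in \eqref{reslattice}. Inside $\Gamma$, the function $Z_0$ equals $1$ only at $0$. Indeed $|Z_0|<1$ elsewhere in the closed right half-plane, and $0<|A_0|<2\pi$ in the left half-disc. By continuity in $t$, each $Z_t$ takes the value $1$ exactly once.

Since $Z_0$ has no zeros on or inside $\Gamma$, there is an absolute $\eta_0\in(0,0.2)$ such that $|Z_t|\ge c$ there whenever $\eta\le\eta_0$. For such $\eta$, take the contour $\Gamma/\bar\sigma$. For $\eta>\eta_0$, Cases 1 and 2 give a uniformly bounded inverse of $A_\sigma$ on a disc $|u|<\rho+2c$, with $c$ absolute. Take the image of the circle $|u|=\rho+c$, whose length is bounded by Cauchy's estimate. This completes the proof of Proposition~\ref{contour}. \qed

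\end{document}
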